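\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sl}{\mathcal{P}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\hf}{\tfrac12}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Tropical $F$-polynomials and Strange Duality on the Projective Plane}
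\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Le Potier's strange duality conjecture on the projective plane, which pairs the theta functions on a moduli space of sheaves of positive rank with those on a moduli space of one-dimensional sheaves. There is no restriction on the rank, the degree or the Chern classes. We compactify the one-dimensional sheaves by the vanishing of a tropical $F$-polynomial, and determine the extremal subobjects of a general sheaf. A residue argument shows that a theta function is determined by its values at the resulting finite set of points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a torsion-free sheaf and $G$ a one-dimensional sheaf on the complex projective plane, with $\chi(V,G)=0$. Then $\RHom(V,G)$ is represented by a square matrix. Its determinant $\theta(V,G)$ vanishes exactly when $\Hom(V,G)\neq 0$.

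Fix a class $v\in K(\PP^2)$ of rank $r>0$ whose moduli space $M(v)$ of semistable sheaves is nonempty. Fix also a class $w$ of rank $0$ and degree $d>0$ with $\chi(v,w)=0$. The determinant of cohomology gives line bundles $\Theta_w$ on $M(v)$ and $\Theta_v$ on $M(w)$, and $\theta$ is a section of $\Theta_w\boxtimes\Theta_v$. So it defines a linear map
$$\mathrm{SD}: H^0(M(v),\Theta_w)^*\to H^0(M(w),\Theta_v).$$

\begin{conjecture}[Le Potier, see \cite{Da}] \label{C:LP}
The map $\mathrm{SD}$ is an isomorphism.
\end{conjecture}

\noindent The conjecture is usually stated for $H^*(V\otimes G)$. The two forms are equivalent (Section \ref{ss:theta}).

Danila proved it for $r=2$, $c_1=0$, $d\le 3$ and small $c_2$ \cite{Da}. Abe proved further cases in rank two, and cases of height zero \cite{Ab1,Ab2}. For $c_1=0$, Yuan proved that $\mathrm{SD}$ is always injective, and that it is bijective if $d\leq 3$ or $c_2\le r+1$ \cite{Y}. To our knowledge even the equality of the two dimensions was open in general. Our main result is the following.

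\begin{theorem}[Theorem \ref{T:SD}] \label{T:intro}
Conjecture \ref{C:LP} holds for all $v$ and $w$ as above. Moreover, if $\dim M(v)>0$, then there is a sheaf $E$ of class $v+w$ such that the common dimension of the two spaces is the number of $V\in M(v)$ with $\Hom(V,E)\neq0$.
\end{theorem}

\noindent In particular, the functions $\theta(V,-)$ span $H^0(M(w),\Theta_v)$, and the functions $\theta(-,G)$ span $H^0(M(v),\Theta_w)$. There is a variant of the conjecture for two classes of positive rank, which we do not treat.

Part of the proof has a parallel in the work of Fei \cite{F}. For a module $M$ over a finite-dimensional algebra and a weight $\delta$, he considers the \emph{tropical $F$-polynomial}
$$f_M(\delta)=\max_{L\hookrightarrow M}\delta(L).$$
He proves that $f_M(n\delta)=\hom(n\delta,M)$ for some $n\geq 1$, where the right side is computed from a general presentation of weight $n\delta$. So the common zeros of the determinantal semi-invariants are governed by subobjects. He goes on to study the Newton polytope formed by the subobjects of a general module.

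A general $V\in M(v)$ is the cokernel of a general presentation over the Beilinson algebra, and $\theta(V,-)$ is its semi-invariant. The domain we use for these functions is not $M(w)$, but the locus where the tropical $F$-polynomial vanishes at the weight $\chi(v,-)$. Here we read Fei's definition in a tilt of the category of coherent sheaves. After a small perturbation of the weight, this locus is a moduli stack $\M_t$ of Bridgeland semistable objects. Theta functions on $M(w)$ extend to it (Proposition \ref{P:compare}). We then find the extremal subobjects of a general sheaf.

\begin{theorem}[Corollary \ref{C:maps}] \label{T:introE}
Suppose that $\dim M(v)>0$. There is a sheaf $E$ of class $v+w$ with the following property. Every nonzero map $E\to G$ with $G\in\M_t$, and every nonzero map $V\to E$ with $V\in M(v)$, is part of a triangle $V\to E\to G$ in which $V$ and $G$ are stable and $\RHom(V,G)=0$.
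\end{theorem}

There are finitely many such triangles, say $n$. The matrix $(\theta(V_i,G_j))$ is diagonal and invertible, so $\mathrm{SD}$ has rank at least $n$. The opposite bound comes from an interpolation theorem (Theorem \ref{T:interp}): a theta function vanishing at all the $G_i$, or at all the $V_i$, is zero. Its proof uses the residue theorem. It needs neither a Verlinde formula nor the vanishing of higher cohomology.

\subsection*{Relation to Earlier Methods}
Bounding the rank of a duality map by counting subobjects of a general object is due to Belkale \cite{Be} and Marian and Oprea \cite{MO} for curves. For quivers see Derksen, Schofield and Weyman \cite{DSW}. This strategy was pursued on surfaces in \cite{BGJ,GL}. In those works the count has to be matched with an independently computed dimension, and Theorem \ref{T:interp} replaces that step.

Several smaller ingredients also have precedents. The description of a point of a moduli space as a degeneracy locus goes back to Ellingsrud and Str{\o}mme \cite{ES}. Residues are used as in the Cayley--Bacharach theorems of \cite{GH}. Lemma \ref{L:ext2} and Proposition \ref{P:compare} are versions of results of Li and Zhao \cite{LZ}, which we prove in the form needed here. In Theorem \ref{T:generic}, the first-order argument follows Schofield \cite{S} and Crawley-Boevey \cite{CB}, and the choice of an extremal subobject is modelled on the study of maximal subbundles \cite{RT}.

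\subsection*{Organization}
Section \ref{S:review} collects the results that we quote. In Section \ref{S:trop} we construct $\M_t$ and compare it with $M(w)$. In Section \ref{S:generic} we prove Theorem \ref{T:introE}. Section \ref{S:interp} contains the interpolation theorem. In Section \ref{S:SD} we prove Theorem \ref{T:intro}.

\subsection*{Notation and Conventions}
We work in $D^b(\PP^2)$ over $\CC$. We write $\hom$ and $\ext^i$ for dimensions, and $\mathcal H^i$ for cohomology sheaves. The \emph{slopes} of a sheaf are the Harder--Narasimhan (HN) slopes for $\mu=\ch_1/\rk$, where torsion has slope $+\infty$. Serre duality reads $\Ext^i(X,Y)^*=\Ext^{2-i}(Y,X(-3))$. The stacks of Gieseker semistable sheaves are denoted by $\M(v)$ and $\M(w)$.

\section{Review on Theta Functions and Stability} \label{S:review}

\subsection{Theta Functions} \label{ss:theta}
Let $\mathcal X$ and $\mathcal Y$ be families of perfect complexes of classes $x$ and $y$ over the same base. Then
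\begin{equation} \label{eq:det}
\det\RHom(\mathcal X,\mathcal Y)\cong\det\RHom(\mathcal X,y)\otimes\det\RHom(x,\mathcal Y).
\end{equation}
Here a class stands for any constant family of that class. This follows from Beilinson's resolution of the diagonal and the formula $\det(P\otimes Q)=(\det P)^{\rk Q}\otimes(\det Q)^{\rk P}$.

For universal families $\mathcal V$ and $\G$ we put
$$\Theta_w=\det\RHom(\mathcal V,w)^{-1},\qquad \Theta_v=\det\RHom(v,\G)^{-1}.$$
These line bundles descend to $M(v)$ and $M(w)$, and have the same sections there as on the stacks.

The functor $G\mapsto G^D=\mathcal Ext^1(G,\OO(-3))$ preserves semistability of one-dimensional sheaves \cite{Ma}. By Serre duality, $R\Gamma(V\otimes^L G)^*\cong\RHom(V,G^D)[1]$, also in families. This identifies $\mathrm{SD}$ with the map considered in \cite{Da}.

Put $\beta=\mu(v)$ and $\Delta=\beta^2/2-\ch_2(v)/r$.

\begin{theorem}[\cite{DL,LP}] \label{T:DL}
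The stacks $\M(v)$ and $\M(w)$ are smooth and irreducible. If $M(v)$ is a point, then it is a direct sum of copies of an exceptional bundle. Otherwise $\Delta>\hf$, and the general sheaf in $M(v)$ is $\mu$-stable, and is locally free if $r\geq2$.
\end{theorem}

\subsection{The Weight of $v$}
From here to the end of Section \ref{S:generic} we assume that $\dim M(v)>0$. We put $N=2\Delta-1>0$ and
$$D(x)=\ch_1(x)-\beta\rk x,\qquad \delta(x)=\chi(v,x)/r.$$
The functions $(\rk,D,\delta)$ are coordinates on $K(\PP^2)_{\mathbb Q}$, in which $v=(r,0,-Nr)$ and $w=(0,d,0)$. With $\ch_2^\beta=\ch_2-\beta\ch_1+\hf\beta^2\rk$, the Riemann--Roch theorem gives
\begin{align}
\label{eq:delta} \delta&=\ch_2^\beta+\tfrac32D+(1-\Delta)\rk,\\
\label{eq:twist} \delta(x(3))-\delta(x)&=3D(x(3)),\\
\label{eq:chi} \chi(x,y)&=\rk x\cdot\delta(y)+\rk y\cdot\delta(x)+N\rk x\rk y-D(x)\bigl(D(y)+3\rk y\bigr).
\end{align}

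\begin{lemma} \label{L:near}
Let $B$ be a $\mu$-semistable torsion-free sheaf. If $\beta-3<\mu(B)\leq\beta$, then $\delta(B)\leq0$. If $\beta<\mu(B)<\beta+3$, then $\delta(B)\leq3D(B)$.
\end{lemma}

\begin{proof}
We may assume that $B$ is $\mu$-stable. Let $V\in M(v)$ be general. In the first case $\Ext^2(V,B)=0$, so we are done unless $\Hom(V,B)\neq0$. Then $B^{**}\cong V^{**}$, and $\chi(v,B)\leq\chi(v,V^{**})$. The last number is $-Nr^2$ if $r\geq2$, and is $1-\Delta\leq0$ if $r=1$.

In the second case $\Hom(B,V)=\Ext^2(B,V)=0$, and $\chi(v,B)=\chi(B,v)+3rD(B)$.
\end{proof}

\subsection{Stability Conditions}
Let $\A$ be the heart formed by the complexes $F$ in degrees $-1$ and $0$ such that $\mathcal H^{-1}(F)$ has slopes $\leq\beta$ and $\mathcal H^0(F)$ has slopes $>\beta$. A subobject in $\A$ of a sheaf is a sheaf. By Serre duality, $\Ext^i$ between objects of $\A$ vanishes unless $0\le i\le2$. For $t>0$ put
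$$\delta_t=\delta-t\rk,\qquad Z_t=-\delta_t+\sqrt{-1}\,D.$$

Suppose that $a$ is a real number and that, for some $\epsilon>0$, we have $\ch_2(B)/\rk B<a-\epsilon$ for all $\mu$-semistable $B$ with $|\mu(B)-\beta|<\epsilon$. Then $(\A,-\ch_2+a\rk+\sqrt{-1}D)$ is a Bridgeland stability condition with the support property, and it depends continuously on $a$ \cite{LZ,FLZ}. By \eqref{eq:delta} and Lemma \ref{L:near}, this applies to $a=\hf\beta^2+\Delta-1+t$. Adding a real multiple of $D$ to the real part, we see that $\sigma_t=(\A,Z_t)$ is a stability condition for every $t>0$.

\begin{theorem}[\cite{Br,PT,BL,AHH}] \label{T:stab}
The conditions $\sigma_t$ have the following properties.
\begin{enumerate}
\item The $\sigma_t$-semistable objects of a given class in $\A$ form an open substack of finite type in the stack of complexes. It has a proper good moduli space, and the stable objects form an open substack.
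\item In a family, it is an open condition to lie in $\A$ and to have all HN phases at most $\hf$.
\item If $F$ is $\sigma_{t'}$-semistable and $t$ is close to $t'$, then the $\sigma_t$-HN factors of $F$ are $\sigma_{t'}$-semistable, of the same phase as $F$.
\end{enumerate}
\end{theorem}

We write $\Sl$ for the slicing of $\sigma_t$, so that $\A=\Sl(0,1]$. The category $\Sl(0)$ consists of the complexes $Y$ in degrees $0$ and $1$ such that $\mathcal H^0(Y)$ is zero or torsion-free and $\mu$-semistable of slope $\beta$, and $\mathcal H^1(Y)$ has finite length. For a nonzero $F\in\Sl[0,\hf]$ we denote by $\phi(F)\in[0,\hf]$ the argument of $Z_t(F)$ divided by $\pi$.

\subsection{Generic Points} \label{ss:KS}
Let $\mathfrak Y$ be an integral closed substack of codimension $c$ in a smooth open substack of the stack of complexes. Let $\Omega$ be an algebraic closure of the function field of a chart of $\mathfrak Y$, and let $Y$ be the corresponding object on $\PP^2_\Omega$. We call $Y$ the \emph{generic object} of $\mathfrak Y$. As an abstract field $\Omega$ is isomorphic to $\CC$, so our results apply over $\Omega$ as well.

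A derivation $\partial$ of $\Omega/\CC$ gives a Kodaira--Spencer class $\partial X\in\Ext^1(X,X)$ for every object $X$ over $\Omega$, and these classes commute with all morphisms. The classes $\partial Y$ span a subspace of codimension at most $c$ in $\Ext^1(Y,Y)$. For a triangle $K\xrightarrow{\iota}Y\xrightarrow{\pi}I$ over $\Omega$ we have $\pi\circ\partial Y\circ\iota=\pi\circ\iota\circ\partial K=0$. Therefore
\begin{equation} \label{eq:KS}
\text{the map } \Ext^1(Y,Y)\to\Ext^1(K,I) \text{ has rank at most } c.
\end{equation}

\section{Tropical $F$-polynomials in the Tilted Heart} \label{S:trop}

\begin{definition}
For $M\in\A$ we put $f_M(\delta_t)=\max_{L\hookrightarrow M}\delta_t(L)$, where $L$ runs over the subobjects of $M$ in $\A$. We denote by $\M_t$ the stack of all $G\in\A$ of class $w$ with $f_G(\delta_t)=0$.
\end{definition}

\noindent The maximum is attained at the step of the HN filtration formed by the factors of phase $>\hf$. So $f_M(\delta_t)=0$ if and only if $M\in\Sl(0,\hf]$. In particular, $\M_t$ is the stack of $\sigma_t$-semistable objects of class $w$.

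\begin{lemma} \label{L:rank}
Let $F$ be $\sigma_t$-semistable of phase in $(0,\hf]$, and put $\nu=\delta_t(F)/D(F)\leq0$. Then $\mathcal H^{-1}(F)$ has slopes $\leq\beta-3$. Every nonzero subobject $J$ of $F$ satisfies
$$D(J)+3\rk J\geq0\quad\text{and}\quad D(J)>\nu\rk J.$$
\end{lemma}

\begin{proof}
Suppose that $\mathcal H^{-1}(F)\ne0$, and let $B$ be its first HN factor, of slope $\beta-\tau$. Then $B[1]$ is a subobject of $F$, so
$$\delta(B)\geq(t+|\nu|\tau)\rk B>0.$$
Lemma \ref{L:near} gives $\tau\geq3$. By \eqref{eq:delta} and the Bogomolov inequality, $\delta(B)/\rk B<\tau^2/2$. Hence $\tau>2|\nu|$.

We have $D(J)>0$, so both inequalities are clear if $\rk J\geq0$. If $\rk J<0$, then $\mathcal H^{-1}(J)\subset\mathcal H^{-1}(F)$ has rank at least $|\rk J|$. So $D(J)\geq\tau|\rk J|$, which implies both.
\end{proof}

\begin{lemma} \label{L:ext2}
Let $F$ and $F'$ be $\sigma_t$-semistable with $0<\phi(F')\leq\phi(F)\leq\hf$. Then $\Ext^2(F',F)=0$.
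\end{lemma}

\begin{proof}
Suppose that there is a nonzero map $F\to F'(-3)$. By Lemma \ref{L:rank}, both objects lie in the heart $\A(-3)$. Let $K$ and $I$ be the kernel and the image in this heart, and put $\nu=\delta_t(F')/D(F')\le0$. Since $I(3)$ is a subobject of $F'$ in $\A$, we have
$$\delta_t(I(3))\leq\nu D(I(3)).$$

Let $B$ be the quotient of $\mathcal H^0(K)$ formed by the HN factors of slope $\leq\beta$. Its slopes lie in $(\beta-3,\beta]$, so $\delta_t(B)\leq0\leq\nu D(B)$ by Lemma \ref{L:near}. Let $K_+$ be the kernel of $K\to B$ in $\A(-3)$, and let $J=F/K_+$. Both $K_+$ and $J$ lie in $\A$; for $J$, note that $\mathcal H^0(J)$ is a quotient of $\mathcal H^0(F)$. So $J$ is a quotient of $F$ in $\A$, and $\delta_t(J)\geq\nu D(J)$. Since $[I]=[J]-[B]$, we get
$$\delta_t(I)\geq\nu D(I).$$

Subtracting the two inequalities and using \eqref{eq:twist}, we find $D(I(3))\leq\nu\rk I(3)$. This contradicts Lemma \ref{L:rank}.
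\end{proof}

\noindent In particular $\M_t$ is smooth.

\begin{proposition} \label{P:compare}
For every $t>0$, the intersection $\M_t\cap\M(w)$ is dense in $\M(w)$, and its complement in $\M_t$ has codimension at least $2$. The stable objects are dense in $\M_t$. Hence $H^0(M(w),\Theta_v)$ embeds in $H^0(\M_t,\Theta_v)$.
\end{proposition}

\begin{proof}
Let $G\in\A$ have class $w$. The set of $t>0$ with $f_G(\delta_t)=0$ is an interval, closed in $(0,\infty)$. We claim that it is nonempty and unbounded if and only if $G\in\M(w)$.

If it is unbounded, then testing the subobject $\mathcal H^{-1}(G)[1]$ shows that $G$ is a sheaf. Its subsheaves satisfy $\chi(L)-\beta D(L)=\delta(L)\leq0$, which is Gieseker semistability. Conversely, let $G\in\M(w)$. A subobject of rank $0$ is a subsheaf. A subobject $L$ of positive rank has $\delta_t(L)\leq f_G(\delta_1)-(t-1)$ for $t\geq1$. This proves the claim.

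Now let $G$ be the generic object of an integral closed substack of codimension $c$ in $\M_t$ or in $\M(w)$. Suppose that, for some $t'>0$, there is an exact sequence $0\to F_1\to G\to F_2\to0$ of nonzero $\sigma_{t'}$-semistable objects of phase $\hf$. By Lemma \ref{L:ext2}, both of the maps
$$\Ext^1(G,G)\to\Ext^1(G,F_2)\to\Ext^1(F_1,F_2)$$
are surjective. Put $\rho=\rk F_1=-\rk F_2$. Since $\delta(F_i)=t'\rk F_i$, we get from \eqref{eq:KS} and \eqref{eq:chi} that
$$c\geq-\chi(F_1,F_2)=(N+2t')\rho^2+D(F_1)\bigl(D(F_2)-3\rho\bigr).$$
By Lemma \ref{L:rank} the right side is always positive. If $\rho<0$, then $D(F_1)\geq3$, and the right side exceeds $9$.

Such a sequence exists if $G$ is strictly semistable in $\M_t$. By Theorem \ref{T:stab}(3) it also exists if $G\in\M(w)\setminus\M_t$, with $t'$ the lower end of the interval of $G$. If $G\in\M_t\setminus\M(w)$, then it exists for the upper end $t'$. In this last case $F_1$ destabilizes $G$ for parameters larger than $t'$, so $\rho<0$. The assertions follow, the last one by Hartogs' theorem.
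\end{proof}

\section{Subobjects of a General Sheaf} \label{S:generic}

\subsection{Two Numerical Lemmas}
We fix a rational number $t>0$, so small that $N\rho^2-3d\rho-d^2>1$ for all $\rho\geq1/(rt)$. From now on, stability of a complex refers to $\sigma_t$.

\begin{lemma} \label{L:small}
If $F$ is stable of phase in $(0,\hf]$ and $D(F)\leq d$, then $\delta(F)\leq0$.
\end{lemma}

\begin{proof}
Otherwise $1/r\leq\delta(F)\leq t\rk F$, so $\rho=\rk F\geq1/(rt)$. By \eqref{eq:chi} we have $\chi(F,F)\geq N\rho^2-3d\rho-d^2>1$. But $\End F=\CC$, and $\Ext^2(F,F)=0$ by Lemma \ref{L:ext2}.
\end{proof}

\begin{lemma} \label{L:num}
Let $x_1,\dots,x_l$ be nonzero classes with sum $v+w$, where $l\geq2$. Suppose that $\delta(x_i)\leq0\leq D(x_i)$ for all $i$, and that $D(x_j)>0$ and $D(x_j)+3\rk x_j\geq0$ for $j\geq2$. Then
$$\sum_{i<j}\chi(x_i,x_j)\leq0,$$
with equality only if $l=2$ and $(x_1,x_2)=(v,w)$.
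\end{lemma}

\begin{proof}
Put $q_i=-\delta(x_i)/N\geq0$ and $c_i=\rk x_i-q_i$. Then $\sum q_i=r$ and $\sum c_i=0$. By \eqref{eq:chi}, the sum is equal to
$$-\frac N2\sum_ic_i^2-N\sum_{i<j}q_iq_j-\sum_{i<j}D(x_i)\bigl(D(x_j)+3\rk x_j\bigr)\leq0.$$
Suppose that it vanishes. Then $\rk x_i=q_i\geq0$ for all $i$, so $D(x_l)+3\rk x_l>0$. Hence $D(x_i)=0$ for $i<l$, which forces $l=2$. Since $x_1\neq0$ we have $q_1>0$, and so $q_2=0$. Thus $x_2=w$.
\end{proof}

\subsection{The General Sheaf}

\begin{lemma} \label{L:exist}
There is a $\sigma_t$-stable sheaf of class $v+w$.
\end{lemma}

\begin{proof}
Take $G\in\M_t\cap\M(w)$, and a $\mu$-stable $V\in M(v)$ that is locally free along the support of $G$. Since $\chi(G,V)=-3rd$, there is a nonsplit extension $0\to V\to E_0\to G\to0$.

Suppose that $E_0$ has a $\mu$-stable torsion-free quotient $B$ of slope $\leq\beta$. Then $V\to B$ is nonzero, so $B^{**}\cong V^{**}$. It follows that the extension class vanishes in $\Ext^1(G,V^{**})=\Ext^1(G,V)$, a contradiction. So $E_0\in\A$, and $0\to E_0\to G\to V[1]\to0$ is exact in $\A$. Therefore $E_0\in\Sl(0,\hf]$. By Theorem \ref{T:stab}(2), the same holds on an open neighborhood $\mathfrak U$ of $E_0$ in the stack of sheaves. By deformation theory, every component of $\mathfrak U$ has dimension at least $-\chi(v+w,v+w)$.

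A member of $\mathfrak U$ that is not stable has a filtration with $l\geq2$ stable factors $F_1,\dots,F_l$, of nonincreasing phases in $(0,\hf]$. Lemma \ref{L:ext2} gives $\Ext^2(F_j,F_i)=0$ for $i\leq j$. So the stack of filtered objects with given classes $[F_i]$ has dimension
$$-\sum_{i\leq j}\chi(F_j,F_i)=-\chi(v+w,v+w)+\sum_{i<j}\chi(F_i,F_j).$$
The last sum is negative by Lemmas \ref{L:rank}, \ref{L:small} and \ref{L:num}, because $D(F_1)>0$. There are countably many such stacks, and the maps forgetting the filtration are representable. So their images do not cover $\mathfrak U$.
\end{proof}

\begin{definition}
Let $E$ be a stable sheaf of class $v+w$. A triangle $K\to E\to I$ is \emph{admissible} if $K$ and $I$ are nonzero objects of $\Sl[0,\hf]$ and $K$ is a sheaf.
\end{definition}

\begin{theorem} \label{T:generic}
There is a stable sheaf $E$ of class $v+w$ such that, in every admissible triangle $K\to E\to I$, the sheaf $K$ is $\mu$-stable of class $v$, the object $I$ is stable of class $w$, and $\RHom(K,I)=0$.
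\end{theorem}

\begin{proof}
The stack of stable sheaves of class $v+w$ is nonempty by Lemma \ref{L:exist} and smooth by Lemma \ref{L:ext2}. Let $E$ be the generic object of one of its components. We prove the statement over $\Omega$. An isomorphism $\Omega\cong\CC$ then gives the required sheaf over $\CC$.

Consider an admissible triangle. Neither $E$ nor $K[1]$ maps nontrivially to $\Sl(0)$, so $I\in\Sl(0,\hf]$. Since $\Hom(\Sl[0,\hf],I[-1])=0$, all HN phases of $K$ are at most $\phi(E)$. As $E$ is stable, it follows that $\phi(K)<\phi(E)<\phi(I)$. We call $\phi(I)-\phi(K)\in(0,\hf]$ the \emph{gap} of the triangle. The number $Z_t(K)$ lies in a lattice, and in the rectangle with opposite corners $0$ and $Z_t(E)$. So the gap takes finitely many values. Take a triangle of minimal gap.

\smallskip
(1) \emph{The object $I$ is stable.} If not, there is an exact sequence $0\to I_1\to I\to I_2\to0$ of nonzero objects of $\Sl(0,\hf]$ with $\phi(I_1)\geq\phi(I)\geq\phi(I_2)$. Let $K'$ be the fiber of $E\to I_2$. It is an extension of $I_1$ by $K$, so $K'\in\Sl[0,\hf]$ and $\phi(K')>\phi(K)$. It is a sheaf, because $E\to\mathcal H^0(I)\to\mathcal H^0(I_2)$ is surjective. So $K'\to E\to I_2$ is admissible and has a smaller gap.

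\smallskip
(2) \emph{The sheaf $K$ is $\sigma_t$-stable if $D(K)>0$, and $\mu$-stable if $D(K)=0$.} If not, there is a triangle $K_1\to K\to K_2$ of nonzero objects of $\Sl[0,\hf]$, with $K_1$ a sheaf and $\phi(K_1)\geq\phi(K)\geq\phi(K_2)$. Indeed, if $D(K)>0$, take for $K_1$ a stable subobject of the first HN factor. It lies in $\A$, and $\mathcal H^{-1}(K_1)\subset\mathcal H^{-1}(K)=0$. If $D(K)=0$, take a proper saturated subsheaf of slope $\beta$. The cone of $K_1\to E$ is an extension of $I$ by $K_2$, so its phase is less than $\phi(I)$. Again we get an admissible triangle with a smaller gap.

\smallskip
In particular, $K$ has only scalar endomorphisms. By Lemmas \ref{L:near}, \ref{L:rank} and \ref{L:small}, we can apply Lemma \ref{L:num} to $([K],[I])$. So $\chi(K,I)\leq0$. Note also that $\Ext^i(K,I)=0$ unless $0\leq i\leq2$.

\smallskip
(3) \emph{We have $\Ext^1(K,I)=0$.} Put $h=\hom(K,E(-3))=\ext^2(E,K)$, and consider
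$$\Ext^1(E,E)\to\Ext^1(E,I)\to\Ext^1(K,I).$$
The cokernel of the first map has dimension at most $h$. The second map is surjective, since $\Ext^2(I,I)=0$. The composite is zero by \eqref{eq:KS}. Hence $\ext^1(K,I)\leq h$.

Suppose that $h>0$, and let $R=\bigoplus_j\Hom(K,E(j))$. The sheaf $E$ has no subsheaf of finite length, so $R_j=0$ for $j\ll0$. A general linear form $\ell$ is a nonzerodivisor on $E$, and hence on $R$. A second general linear form is a nonzerodivisor on $E/\ell E$, and hence on $R/\ell R\subset\bigoplus_j\Hom(K,(E/\ell E)(j))$. So $\dim R_j-\dim R_{j-1}$ is nondecreasing, and it is positive for $j\geq-3$. This gives $\hom(K,E)\geq h+3$, and therefore $\hom(K,I)\geq h+2$. Then $\chi(K,I)\geq2$, a contradiction. So $h=0$.

\smallskip
By (3) we have $\chi(K,I)\geq0$, with equality only if $\RHom(K,I)=0$. Lemma \ref{L:num} now shows that $[K]=v$, $[I]=w$ and $\RHom(K,I)=0$. So the minimal gap is $\hf$, the largest possible value. Hence every admissible triangle has minimal gap, and the conclusions hold for all of them.
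\end{proof}

\begin{corollary} \label{C:maps}
Let $E$ be as in Theorem \ref{T:generic}. Every nonzero map $E\to G$ with $G\in\M_t$, and every nonzero map $V\to E$ with $V\in\M(v)$, is part of an admissible triangle.
\end{corollary}

\begin{proof}
Let $E\to G$ be nonzero. If its kernel in $\A$ is nonzero, then the kernel and the image form an admissible triangle with $D(K)>0$, which is impossible. So $E$ is a subobject of $G$, and $D(G/E)=0$. Thus the fiber $Y$ of $E\to G$ lies in $\Sl(0)$. The cone of $\mathcal H^0(Y)\to E$ is an extension of $G$ by $\mathcal H^1(Y)[-1]\in\Sl(0)$, so this map gives an admissible triangle. Hence $\mathcal H^0(Y)$ has class $v$, and $\mathcal H^1(Y)=0$.

Let $V\to E$ be nonzero. Its cone $I$ lies in $\A$ and has class $w$. Let $I_+\subset I$ be the step of the HN filtration with phases $>\hf$, at which $f_I(\delta_t)$ is attained. Then $I'=I/I_+$ lies in $\Sl(0,\hf]$, and it is nonzero since $\delta_t(I)=0$. The fiber $K$ of $E\to I'$ is nonzero, since $V\to E$ factors through it. It sits in triangles
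$$V\to K\to I_+\quad\text{and}\quad I'[-1]\to K\to E.$$
The first shows that $K$ has phases $\geq0$ and no cohomology in positive degrees. The second shows that $K$ has phases $\leq\hf$ and no cohomology in negative degrees. So $K\to E\to I'$ is admissible, and $[K]=v$. Then $[I_+]=0$, so $I_+=0$ and $K=V$.
\end{proof}

\section{An Interpolation Theorem} \label{S:interp}

In this section $x$ is a class with $m=-\chi(x,x)\geq1$, and $\M$ is an open substack of finite type in the stack of complexes of class $x$. We denote the universal object by $\G$, and we assume the following.
\begin{enumerate}
\item[(a)] $\Ext^i(G,G')=0$ for all $G,G'\in\M$ and $i\neq0,1$.
\item[(b)] $\M$ has a proper good moduli space. There is a dense open substack of \emph{stable} objects, which is the preimage of an open subset of that space and is a $\mathbb G_m$-gerbe over it. If $G$ is stable, then $\Hom(G',G)=0$ for every other $G'\in\M$.
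\end{enumerate}

Let $\overline\M$ be the rigidification of $\M$ by the scalars. It is smooth of dimension $m+1$. We identify sheaves on $\overline\M$ with sheaves of weight $0$ on $\M$. By \eqref{eq:det}, the canonical bundle of $\overline\M$ is
\begin{equation} \label{eq:K}
\omega=\det\RHom(\G,\G)\cong\det\RHom(\G,x)\otimes\det\RHom(x,\G).
\end{equation}

\begin{lemma} \label{L:residue}
Let $G_0$ be a stable point. The map $H^{m+1}_{G_0}(\overline\M,\omega)\to H^{m+1}(\overline\M,\omega)$ is injective on the one-dimensional subspace killed by the maximal ideal.
\end{lemma}

\begin{proof}
We use Kirwan's partial desingularization \cite{Ki}, in the form given in \cite{ER}. There is a morphism $p:\widetilde\M\to\overline\M$ from a smooth proper Deligne--Mumford stack, which is an isomorphism over the stable locus. It is a composite of blow-ups along smooth centers and open immersions. So there is a map $p^*\omega\to\omega_{\widetilde\M}$, which is the identity over the stable locus. Pull back along $p$ and apply the trace map of $\widetilde\M$. On $H^{m+1}_{G_0}$ the composite is the Grothendieck residue at $G_0$, and this is nonzero on the given subspace.
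\end{proof}

\begin{theorem} \label{T:interp}
Let $E$ be an object of class $y+x$, where $\chi(y,x)=0$. Assume that
\begin{enumerate}
\item[(c)] $\Ext^i(E,G)=0$ for all $G\in\M$ and $i\neq0,1$;
\item[(d)] if $E\to G$ is nonzero and $G\in\M$, then $G$ is stable and the induced map $\RHom(G,G)\to\RHom(E,G)$ is an isomorphism.
\end{enumerate}
Then $Z=\{G\in\M\mid\Hom(E,G)\neq0\}$ is finite. A section of $\Theta=\det\RHom(y,\G)^{-1}$ that vanishes at every point of $Z$ is zero.
\end{theorem}

\begin{proof}
(1) \emph{Finiteness.} Near a point $G$ of $Z$, the stack $\overline\M$ is \'etale locally a smooth variety carrying a universal family. By (c) and (d), the complex $\RHom(E,\G)$ has the local form
\begin{equation} \label{eq:local}
\OO\xrightarrow{(z_0,\dots,z_m)}\OO^{m+1}.
\end{equation}
The differential of $z$ at $G$ is the isomorphism $\Ext^1(G,G)\to\Ext^1(E,G)$. So the $z_i$ are local coordinates, and $G$ is isolated in the closed set $Z$. Hence $Z$ is finite.

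Fix a stable point $G_0\notin Z$. Near $G_0$ the complex $\RHom(\G,G_0)$ also has the form \eqref{eq:local}, with the $z_i$ local coordinates.

\smallskip
(2) \emph{A Cauchy kernel.} On $U=\M\setminus(Z\cup\{G_0\})$ we have
$$\RHom(E,\G)=\mathcal E[-1],\qquad\RHom(\G,G_0)=\mathcal F[-1],$$
where $\mathcal E$ and $\mathcal F$ are vector bundles of rank $m$. Also $\RHom(E,G_0)=H[-1]$ with $\dim H=m$. Composition of morphisms is a map
\begin{equation} \label{eq:comp}
\RHom(E,\G)\otimes\RHom(\G,G_0)\to H[-1]\otimes\OO
\end{equation}
in the derived category of $\M$. Over $U$ it is a class
$$\kappa\in H^1(U,\mathcal E^*\otimes\mathcal F^*\otimes H).$$
Take the $m$-th cup power of $\kappa$, and project each of the three tensor factors to its top exterior power. By \eqref{eq:K}, we get a class
$$\eta\in H^m(U,\det\mathcal E^*\otimes\det\mathcal F^*\otimes\det H)\cong H^m(U,\omega\otimes\Theta^{-1}).$$

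\smallskip
(3) \emph{The poles of $\eta$.} Work on a small affine \'etale neighborhood of a point of $Z$. There $\RHom(\G,G_0)$ is a shifted free module $\mathcal F[-1]$. The source of \eqref{eq:comp} is the complex $\mathcal F\to\mathcal F^{m+1}$ in degrees $1$ and $2$. So \eqref{eq:comp} is represented by a map of free modules $\tau:\mathcal F\to H\otimes\OO$.

On the punctured neighborhood we therefore have $\kappa=\pm e\otimes\tau$, where $e\in H^1(\mathcal E^*)$ is the class of
$$0\to\OO\xrightarrow{z}\OO^{m+1}\to\mathcal E\to0.$$
This is the pullback of the Euler sequence along the map $[z]$ to $\PP^m$. The $m$-th power of the class of the Euler sequence generates $H^m(\PP^m,\Omega^m)$. Hence, in local trivializations, the image of $\eta$ in the local cohomology $H^{m+1}$ at the point is a unit multiple of
\begin{equation} \label{eq:pole}
\det\tau\cdot\left[\frac1{z_0z_1\cdots z_m}\right].
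\end{equation}
This class is killed by the maximal ideal.

At $G_0$ the same computation applies with $\mathcal E$ and $\mathcal F$ exchanged. Now $\tau:\mathcal E\to H\otimes\OO$ specializes at $G_0$ to composition with $\mathrm{id}_{G_0}$, which is an isomorphism. So at $G_0$ the class \eqref{eq:pole} is nonzero.

\smallskip
(4) \emph{Conclusion.} Let $s$ be a section of $\Theta$ that vanishes on $Z$. By (3), the class $s\eta\in H^m(U,\omega)$ has zero image in $H^{m+1}_Z(\overline\M,\omega)$. Its image in $H^{m+1}_{G_0}(\overline\M,\omega)$ is $s(G_0)$ times a nonzero class killed by the maximal ideal. The sequence
$$H^m(U,\omega)\to H^{m+1}_Z(\overline\M,\omega)\oplus H^{m+1}_{G_0}(\overline\M,\omega)\to H^{m+1}(\overline\M,\omega)$$
is exact. So Lemma \ref{L:residue} gives $s(G_0)=0$. Since the stable points outside $Z$ are dense, $s=0$.
\end{proof}

\section{Strange Duality} \label{S:SD}

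\subsection{The Exceptional Case}
When $M(v)$ is a point, a general presentation does the work directly.

\begin{proposition} \label{P:exc}
Let $B$ be an exceptional bundle with $\chi(B,w)=0$, and let $v=k[B]$. Then $\theta(B,-)\neq0$, and $\theta(B,-)^k$ spans $H^0(M(w),\Theta_v)$.
\end{proposition}

\begin{proof}
We use two facts from \cite{Dr}. First, $B$ belongs to a full strong exceptional collection of bundles $(B_1,B_2,B)$ with $\mu(B_2)-\mu(B_1)\geq1$. Second, $\Ext^1(B',B'')=0$ for exceptional bundles with $\mu(B')\leq\mu(B'')$. So $H^1(B_1^*\otimes B_2(-1))=0$, and $H^2(B_1^*\otimes B_2(-2))=0$ by stability. Thus $B_1^*\otimes B_2$ is $0$-regular, and hence globally generated.

Since $\chi(B,w)=0$, we have $w=b[B_2]-a[B_1]$, where $a,b>0$ because $w$ has rank $0$ and positive degree. Let $W=\Hom(B_1^a,B_2^b)$. For each point $p\in\PP^2$, the determinant of the map on the fibers at $p$ is an irreducible polynomial $\det_p$ on $W$. These polynomials are not all proportional, because an injective map degenerates at some points and not at others. So the open set $W^\circ$ of injective maps has a complement of codimension at least $2$.

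The cokernel $G$ of a map in $W^\circ$ satisfies $\RHom(B,G)=0$. For a subsheaf $L\subset G$ we get $\chi(B,L)\leq\hom(B,L)=0$, so $G$ is semistable. The map $W\to\Ext^1(G,G)$ is surjective, because $(B_1,B_2)$ is a strong exceptional pair. Hence $W^\circ\to\M(w)$ is smooth, and so it is dominant.

For $s\in H^0(M(w),\Theta_v)$, the quotient $s/\theta(B,-)^k$ is a regular function on $W^\circ$. It extends to $W$ and is invariant under scaling, so it is constant.
\end{proof}

\subsection{The General Case}

\begin{theorem} \label{T:SD}
The map $\mathrm{SD}$ is an isomorphism. If $\dim M(v)>0$ and $E$ is as in Theorem \ref{T:generic}, then
$$h^0(M(v),\Theta_w)=h^0(M(w),\Theta_v)=\#\{V\in M(v)\mid\Hom(V,E)\neq0\}.$$
\end{theorem}

\begin{proof}
If $M(v)$ is a point, we use Theorem \ref{T:DL} and Proposition \ref{P:exc}. So assume that $\dim M(v)>0$.

Let $V\to E\to G$ be an admissible triangle. Since $\RHom(V,G)=0$, the maps
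\begin{equation} \label{eq:isos}
\RHom(G,G)\to\RHom(E,G)\quad\text{and}\quad\RHom(V,V)\to\RHom(V,E)
\end{equation}
are isomorphisms. In particular $\hom(E,G)=\hom(V,E)=1$, so each of $V$ and $G$ determines the other.

We apply Theorem \ref{T:interp} to $\M_t$, with $x=w$, $y=v$ and $m=d^2$. Conditions (a) and (c) hold by Lemma \ref{L:ext2}, and (b) holds by Theorem \ref{T:stab} and Proposition \ref{P:compare}. Condition (d) holds by Theorem \ref{T:generic}, Corollary \ref{C:maps} and \eqref{eq:isos}. So there are finitely many admissible triangles $V_i\to E\to G_i$ up to isomorphism, say $1\leq i\leq n$, and
$$h^0(M(w),\Theta_v)\leq h^0(\M_t,\Theta_v)\leq n.$$

Next we apply Theorem \ref{T:interp} to the stack of derived duals $V^\vee$ with $V\in\M(v)$, and to the object $E^\vee$. Here $x=v^\vee$, $y=w^\vee$ and $m=Nr^2$, and the line bundle $\Theta$ is $\Theta_w$. Conditions (a) and (b) are standard properties of Gieseker stability, together with Theorem \ref{T:DL}. We have $\RHom(E^\vee,V^\vee)=\RHom(V,E)$. Condition (c) holds because $E$ has slopes $>\beta$, so that $\Hom(E,V(-3))=0$. Condition (d) holds as before. Hence
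$$h^0(M(v),\Theta_w)\leq n.$$

Finally, let $V\in\M(v)$ and $G\in\M_t$. Then $\Ext^i(V,G)=0$ for $i\neq0,1$, since $\mathcal H^{-1}(G)$ has slopes $\leq\beta-3$ and $\mathcal H^0(G)$ has slopes $>\beta$. So $\theta$ is defined on $\M(v)\times\M_t$. By Proposition \ref{P:compare}, it is the image there of the tensor that defines $\mathrm{SD}$.

We know that $\theta(V_i,G_i)\neq0$. For $i\neq j$ the composite $V_i\to E\to G_j$ is nonzero. Otherwise $E\to G_j$ would factor through a nonzero map $G_i\to G_j$ between nonisomorphic stable objects of the same phase. So $\theta(V_i,G_j)=0$ for $i\neq j$, and $\mathrm{SD}$ has rank at least $n$. Its source and its target both have dimension at most $n$, so it is an isomorphism.
\end{proof}

\begin{example}
We check the count in rank one. Let $v$ be the class of an ideal sheaf of $k\geq1$ points, and put $h=h^0(\OO(d))$. A general torsion-free sheaf of class $v+w$ is $E=I_S(d)$, where $S$ is a set of $h+k-1$ general points.

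A nonzero map $I_T\to E$ is given by a curve of degree $d$ through the points of $S$ outside $T$. For $T$ of length $k$, such a curve exists exactly when $T\subset S$. So the count is $\binom{h+k-1}{k}$. This agrees with the dimension of $H^0(M(v),\Theta_w)=\operatorname{Sym}^kH^0(\OO(d))$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ab1} T. Abe, \emph{Deformation of rank 2 quasi-bundles and some strange dualities for rational surfaces}, Duke Math. J. 155 (2010).

\bibitem{Ab2} T. Abe, \emph{Strange duality for height zero moduli spaces of sheaves on $\PP^2$}, Michigan Math. J. 64 (2015).

\bibitem{AHH} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem{BL} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).

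\bibitem{Be} P. Belkale, \emph{The strange duality conjecture for generic curves}, J. Amer. Math. Soc. 21 (2008).

\bibitem{BGJ} A. Bertram, T. Goller and D. Johnson, \emph{Le Potier's strange duality, quot schemes, and multiple point formulas for del Pezzo surfaces}, preprint (2016).

\bibitem{Br} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem{CB} W. Crawley-Boevey, \emph{On homomorphisms from a fixed representation to a general representation of a quiver}, Trans. Amer. Math. Soc. 348 (1996).

\bibitem{Da} G. Danila, \emph{R\'esultats sur la conjecture de dualit\'e \'etrange sur le plan projectif}, Bull. Soc. Math. France 130 (2002).

\bibitem{DSW} H. Derksen, A. Schofield and J. Weyman, \emph{On the number of subrepresentations of a general quiver representation}, J. London Math. Soc. 76 (2007).

\bibitem{Dr} J.-M. Dr\'ezet, \emph{Fibr\'es exceptionnels et suite spectrale de Beilinson g\'en\'eralis\'ee sur $\PP_2(\CC)$}, Math. Ann. 275 (1986).

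\bibitem{DL} J.-M. Dr\'ezet and J. Le Potier, \emph{Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

\bibitem{ER} D. Edidin and D. Rydh, \emph{Canonical reduction of stabilizers for Artin stacks with good moduli spaces}, Duke Math. J. 170 (2021).

\bibitem{ES} G. Ellingsrud and S. A. Str{\o}mme, \emph{Towards the Chow ring of the Hilbert scheme of $\PP^2$}, J. Reine Angew. Math. 441 (1993).

\bibitem{F} J. Fei, \emph{Tropical $F$-polynomials and general presentations}, arXiv:1911.10513.

\bibitem{FLZ} L. Fu, C. Li and X. Zhao, \emph{Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{GL} T. Goller and Y. Lin, \emph{Gaeta resolutions and strange duality over rational surfaces}, preprint (2022).

\bibitem{GH} P. Griffiths and J. Harris, \emph{Residues and zero-cycles on algebraic varieties}, Ann. of Math. 108 (1978).

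\bibitem{Ki} F. Kirwan, \emph{Partial desingularisations of quotients of nonsingular varieties and their Betti numbers}, Ann. of Math. 122 (1985).

\bibitem{LP} J. Le Potier, \emph{Faisceaux semi-stables de dimension 1 sur le plan projectif}, Rev. Roumaine Math. Pures Appl. 38 (1993).

\bibitem{LZ} C. Li and X. Zhao, \emph{Birational models of moduli spaces of coherent sheaves on the projective plane}, Geom. Topol. 23 (2019).

\bibitem{Ma} M. Maican, \emph{A duality result for moduli spaces of semistable sheaves supported on projective curves}, Rend. Semin. Mat. Univ. Padova 123 (2010).

\bibitem{MO} A. Marian and D. Oprea, \emph{The level-rank duality for non-abelian theta functions}, Invent. Math. 168 (2007).

\bibitem{PT} D. Piyaratne and Y. Toda, \emph{Moduli of Bridgeland semistable objects on 3-folds and Donaldson--Thomas invariants}, J. Reine Angew. Math. 747 (2019).

\bibitem{RT} B. Russo and M. Teixidor i Bigas, \emph{On a conjecture of Lange}, J. Algebraic Geom. 8 (1999).

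\bibitem{S} A. Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. 65 (1992).

\bibitem{Y} Y. Yuan, \emph{Strange duality on $\PP^2$ via quiver representations}, Adv. Math. 377 (2021).

\end{thebibliography}

\end{document}
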